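# The cone of curves and Mori contractions of compact Kähler spaces

Claude

*Autonomous unpublished manuscript*

## Introduction

Our starting point is the Main Theorem of Peternell's paper "Towards a Mori theory on compact Kähler threefolds, II" [Pe98]. For a compact Kähler space $X$, let $N_1(X)$ be the span of the classes of curves in the dual of $H^{1,1}(X)$. Let $\overline{NE}(X)$ be the closed cone generated by these classes, and let $\overline{NA}(X)$ be the dual of the Kähler cone. We prove the following result.

**Main Theorem** *Let $X$ be a normal compact Kähler space of any dimension and $(X,\Delta)$ a klt pair with rational boundary, for instance $X$ smooth and $\Delta=0$.*

*(1) We have $\overline{NE}(X)=\overline{NA}(X)\cap N_1(X)$. If $X$ is smooth, then every rational class in $\overline{NA}(X)$ lies in $\overline{NE}(X)$.*

*(2) The cones $\overline{NE}(X)$ and $\overline{NA}(X)$ have the same $(K_X+\Delta)$-negative extremal faces, and a non-zero one exists if $K_X+\Delta$ is not nef. Every such face $\mathcal F$ is spanned by finitely many rational curves. There is a projective morphism $\varphi:X\to Y$ onto a normal compact **Kähler** space, with $\varphi_*\mathcal O_X=\mathcal O_Y$, which contracts precisely the curves with class in $\mathcal F$.*

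*(3) Let $\varphi:X\to Y$ be a holomorphic map, not an isomorphism, such that $\varphi_*\mathcal O_X=\mathcal O_Y$ and $-(K_X+\Delta)$ is $\varphi$-ample. Assume that $\varphi$ contracts precisely the curves with class in a ray $R$. Then $Y$ is Kähler if and only if $R$ is extremal in $\overline{NE}(X)$.*

Peternell constructed a rational curve and a contraction on a non-algebraic Kähler threefold with $K_X$ not nef. He assumed that $X$ can be approximated algebraically, or that $\kappa(X)=2$, or that $X$ has a good minimal model. When the contraction is the blow-up of a curve, he left open whether the target is Kähler and whether the ray is extremal in $\overline{NE}(X)$. He expected these two properties to be equivalent [Pe98, Remark after 3.11].

Later work replaced $\overline{NE}(X)$ by the larger cone $\overline{NA}(X)$. For this cone, the cone and contraction theorems are due to Höring–Peternell [HP15, HP16] in dimension three. In general they follow from work of Ou [Ou25], Hacon–Păun [HaP24], Hacon–Li–Xie [HLX26] and Hacon–Xie [HX26]. So it is known that *some* contraction with Kähler target exists if $K_X+\Delta$ is not nef.

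These results do not say whether a *given* negative extremal ray of $\overline{NE}(X)$ can be contracted, which is what Mori's theorem asserts for projective manifolds. Part (2) answers this, and part (3) confirms Peternell's expectation in all dimensions. The word "precisely" in (3) is needed already for projective threefolds, because the two rulings of an exceptional quadric may be homologous.

Both parts rest on (1), which is a Kleiman criterion for Kähler spaces, see (7.3). For projective manifolds it is a consequence of Kleiman's theorem [BDPP13]. Rational points in the interior of $\overline{NA}(X)$ were studied by Oguiso–Peternell [OP04]. On a non-algebraic manifold the difficulty lies on the boundary. To our knowledge (1) is new even for threefolds.

Here is the plan of the proof. Let $T$ be an extremal closed positive current whose class is dominated by a rational class, and let $V$ be the smallest subvariety carrying $T$. We do not know that $V$ is algebraic. We find many algebraic subvarieties in $V$, as the torsion loci of a section of a family of tori. A Morse inequality then shows that they account for the class of $T$ (sect. 3).

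The family of tori is constructed in sect. 4, using a decomposition of $X$ obtained in sects. 5 and 6. Rationality does not pass in an obvious way from $X$ to $V$. We replace it by boundedness under certain semigroups, built from the Hodge group, which act on the Kähler cone (sect. 2).

The proof uses the contraction and abundance theorems of several preprints from 2026. The statements needed are recalled in (0.2) and (0.3).

## A Motivation

Let $C$ be a smooth rational curve with normal bundle $\mathcal O(-1)^{\oplus2}$ in a Kähler threefold $Y$, and let $X$ be the blow-up of $C$. The exceptional quadric has two $K_X$-negative rulings $f$ and $l$, where $f$ is contracted in $Y$.

Suppose that the class of $C$ contains a closed positive current $T$ without mass on $C$. Its strict transform $T'$ satisfies $[l]=[T']+c[f]$ with $c\geq1$, so $l$ is not extremal in $\overline{NA}(X)$. But if $C$ were the only curve in $Y$, then $l$ would be extremal in $\overline{NE}(X)$. Thus even this case of the Main Theorem requires us to construct new curves from a current on which $K_Y$ has degree zero.

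## Preliminaries

**(0.1)** Subvarieties are irreducible. A *fibration* is a surjective holomorphic map with connected fibres. A *cover* is a surjective, generically finite, projective morphism of compact Kähler manifolds. Resolutions are projective, and every generically finite map becomes projective after blowing up its source. To restrict a class to a subvariety $Z$ means to pull it back to a resolution $\tilde Z$. Hodge structures and polarizations are rational unless stated otherwise, and variations of Hodge structure have an integral structure.

For smooth $X$, the cone $\overline{NA}(X)\subset H_2(X,\mathbf R)$ consists of the classes of closed positive currents of bidimension $(1,1)$. If $\mu:\tilde X\to X$ resolves a klt space, then $\mu_*\overline{NA}(\tilde X)=\overline{NA}(X)$, and the kernel of $\mu_*$ is spanned by contracted curves [HX26, §2.4].

We use two theorems on a compact Kähler manifold of dimension $n$.

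(a) A nef class $x$ is big if $x^n>0$, and Kähler if $x^{\dim Z}\cdot Z>0$ for all subvarieties $Z$ [DP04].

(b) If $x,y$ are nef and $x^n>nx^{n-1}y$, then $x-y$ is big [Po16].

**(0.2)** Let $(X,\Delta)$ be a compact Kähler klt pair. Theorems 1.3 and 1.4 of [HX26] give the following.

(a) Every class in $\overline{NA}(X)$ is the sum of a $(K_X+\Delta)$-non-negative class in $\overline{NA}(X)$ and a non-negative combination of rational curves. Every negative extremal face of $\overline{NA}(X)$ is spanned by finitely many rational curves and has a projective contraction onto a normal Kähler space.

(b) If $K_X=0$ and $x$ is nef and big, then $x$ is the pull-back of a Kähler class under a fibration with Moishezon fibres.

**(0.3)** We need two forms of abundance.

(a) A non-uniruled compact Kähler manifold is bimeromorphic to a klt Kähler space with semiample canonical divisor. For a compact Kähler klt pair with rational boundary, $K_X+\Delta$ is semiample if it is nef. See [OAI26a, OAI26b], together with [HW26, Cor. 1.2] or [HL26, Thm. 1.1, Cor. 1.2].

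(b) On a projective klt variety with $K_X=0$, every nef line bundle is numerically equivalent to a semiample $\mathbf Q$-divisor [OAI26c].

**(0.4)** Let $F$ be a klt compact Kähler space with $K_F\equiv0$. By [BGL22], a finite quasi-étale covering of $F$ is a product of a torus, of varieties without reflexive 2-forms, and of primitive symplectic varieties.

Let $(S,\sigma)$ be primitive symplectic of dimension $2n$. We use the following facts from [BL22].

(a) $S$ has canonical singularities, and $H^1(\mathcal O_S)=H^0(T_S)=0$.

(b) $H^2(S,\mathbf Q)$ is a pure Hodge structure with $H^{2,0}=\mathbf C\sigma$. It carries a rational quadratic form $q$ of signature $(3,b_2-3)$, positive on Kähler classes, with $x^{2n}=c\,q(x)^n$ for a constant $c>0$.

(c) $S$ is projective if $q(L)>0$ for some line bundle $L$.

(d) Small locally trivial deformations of $S$ are primitive symplectic and have a simultaneous resolution. The period map identifies their universal base with an open subset of the quadric $\{q=0\}$. A line bundle $L$ extends over the hypersurface $L^\perp$.

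**(0.5)** Let $f:Y\to B$ be a fibration from a compact Kähler manifold to a projective manifold, smooth over the Zariski open set $B^\circ$. Let $F$ be a smooth fibre and put $\mathcal R=R^1f_*\mathbf Q|_{B^\circ}$. Let $L^1$ be the kernel of $H^2(Y,\mathbf Q)\to H^2(F,\mathbf Q)$. The Leray spectral sequence gives a map
$$e:L^1\to H^1(B^\circ,\mathcal R).$$
Its kernel $L^2$ is spanned by $f^*H^2(B,\mathbf Q)$ and the classes of vertical divisors. The following facts are standard [Dl71, Dl87, Zu79, Sa90].

(a) $\mathcal R$ is semisimple, and its isotypic components are subvariations. Moreover $\mathcal R_{\mathbf C}$ is a direct sum of complex subvariations which are irreducible as local systems.

(b) For subvariations $\Lambda\subset\mathcal R$, the groups $H^1(B^\circ,\Lambda)$ carry functorial mixed Hodge structures, graded polarizable if $\Lambda$ is polarizable. The map $e$ is a morphism.

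(c) If $\Lambda$ extends to $B$ as a local system, then it extends as a variation. In that case the weight two part of $H^1(B^\circ,\Lambda)$ is $H^1(B,\Lambda)$, and the sequence
$$0\to H^1(B,\Lambda)\to H^1(Y,f^*\Lambda)\to H^0(B^\circ,\mathcal R\otimes\Lambda)\to0$$
is exact.

After a cover of $B$ we may assume that $B\setminus B^\circ$ is a normal crossing divisor with unipotent local monodromies. We then write
$$\mathcal R=\Lambda\oplus\mathcal R',\tag{0.5.1}$$
where $\Lambda$ is the sum of the isotypic components which extend to $B$. A unipotent unitary matrix is trivial, so $\mathcal R'_{\mathbf C}$ has no non-zero unitary local subsystem.

**(0.6)** We also use the following observation, cf. [CH24]. Let $f:Y\to B$ be a fibration of compact Kähler manifolds of relative dimension $l$. Let $\lambda\in H^2(Y,\mathbf Q)$ satisfy $v=\lambda^l\cdot F\neq0$ and $\lambda=\lambda^{1,1}+f^*\rho$ for some class $\rho$. Then
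$$f_*\lambda^{l+1}=f_*(\lambda^{1,1})^{l+1}+(l+1)v\rho .$$
Hence $\lambda-f^*f_*\lambda^{l+1}/((l+1)v)$ is a rational class of type $(1,1)$.

## 1. Extremal currents

**(1.1)** The letter $T$ always denotes a closed positive current of bidimension $(1,1)$ on a compact Kähler manifold. We call $T$ *extremal* if it spans an extremal ray in the cone of all such currents. By Krein–Milman, every extremal ray of $\overline{NA}(X)$ contains the class of an extremal current.

For an analytic set $A$, the current $\mathbf 1_AT$ is closed [Sk82]. So an extremal $T$ is supported on a smallest subvariety, its *carrier*, and it has no mass on proper analytic subsets of the carrier.

**1.2 Lemma** *Assume that $T$ has no mass on proper analytic subsets of $X$. Let $\Theta$ be a closed positive $(1,1)$-current which is smooth on an open set $U$. Then $\{\Theta\}\cdot T\geq\int_U\Theta\wedge T$. In particular, big classes are non-negative on $T$.*

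**Proof.** Let $\theta$ be a smooth closed $(1,1)$-form. Let $\psi$ be quasi-plurisubharmonic, smooth outside an analytic set $A$ with $\mathbf 1_AT=0$, and tending to $-\infty$ along $A$. Let $\psi_j$ be the regularized maximum of $\psi$ and $-j$. The smooth forms $\theta+dd^c\psi_j$ are uniformly bounded below, so Fatou's lemma gives
$$\{\theta\}\cdot T\geq\int_{X\setminus A}(\theta+dd^c\psi)\wedge T.\tag{$*$}$$
Now take $\theta\in\{\Theta\}$, a Kähler form $\omega$, and a cut-off function $0\leq\chi\leq1$ with compact support in $U$. For every $\varepsilon>0$, Demailly's regularization [De92] gives such a $\psi$ with $\theta+dd^c\psi\geq\chi\Theta-\varepsilon\omega$. Let $\varepsilon\to0$ and $\chi\to\mathbf 1_U$. ∎

**1.3 Lemma** *Let $g:Y\to X$ be a holomorphic map of compact Kähler manifolds, and let $T$ be extremal with carrier contained in $g(Y)$. Then $T=g_*T'$ for an extremal current $T'$.*

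**Proof.** Take an embedded resolution $\tilde V$ of the carrier. Outside the centres, a Kähler form on the blown-up manifold has the form $\theta+dd^c\psi$ occurring in $(*)$. So the lift of $T$ has finite mass, and it extends by zero to a closed current $\tilde T$ on $\tilde V$.

Let $g_1:Y_1\to\tilde V$ be a resolution of a dominant component of $Y\times_X\tilde V$. Let $l$ be its relative dimension and $\omega_1$ a Kähler form on $Y_1$. Over the regular values of $g_1$, the current $g_1^*\tilde T\wedge\omega_1^l$ has finite mass, by (1.2) applied to $g_{1*}\omega_1^{l+1}$. Extend it by zero and push it to $Y$. The result maps to a positive multiple of $T$.

The currents $T'$ with $g_*T'\in\mathbf R_{\geq0}T$ form a closed face. By Krein–Milman, this face has an extremal element with non-zero image. ∎

**(1.4)** Call $T$ *generic* on $V$ if it has no mass on proper analytic subsets and if $d\phi\wedge T\neq0$ for every non-constant meromorphic function $\phi$.

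Suppose that $T$ is extremal and that $\phi$ is a holomorphic map with $d\phi\wedge T=0$. Then $\chi(\phi)T$ is closed for every smooth function $\chi$, so $T$ is supported in one fibre of $\phi$. Together with (1.3), this shows that an extremal current with carrier $V$ is generic. The direct image of a generic current under a surjective map is generic.

## 2. The Hodge group and the Kähler cone

**(2.1)** Let $G$ be the Hodge group of a finite direct sum of Hodge structures which contains all those under consideration. It is the smallest $\mathbf Q$-group containing the circle action. Enlarging the direct sum is harmless, since the new group maps onto the old one, and so does its unipotent radical.

Morphisms of Hodge structures are $G$-equivariant. In particular this holds for cup products, pull-backs, direct images and integration over subvarieties. The fixed vectors are the linear combinations of Hodge classes.

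Let $\mathfrak g$ be the Lie algebra of $G$, with $\mathfrak g_{\mathbf C}=\bigoplus\mathfrak g^{p,-p}$. Let $\mathfrak u$ be the Lie algebra of the unipotent radical. It annihilates every polarizable Hodge structure. Conversely, a Hodge structure annihilated by $\mathfrak u$ is semisimple.

We call the following operators *admissible*:
$$A=\xi\quad(\xi\in\mathfrak g^{0,0}\text{ real}),\qquad A=-(\xi\bar\xi+\bar\xi\xi)\quad(\xi\in\mathfrak g^{1,-1}).$$
They preserve $H^{1,1}(X,\mathbf R)$.

**2.2 Theorem** *Let $A$ be admissible and $\omega$ a Kähler class on the compact manifold $X$. Then $\omega_t=e^{tA}\omega$ is Kähler for all $t\geq0$. For every subvariety $Z$ of dimension $d$, the volume $\int_Z\omega_t^d$ is non-decreasing in $t$.*

**Proof.** For operators of the first kind the volumes are constant. For the second kind, put $\sigma_t=\xi\omega_t\in H^{2,0}(X)$. The operator $\bar\xi$ is a derivation and $\int_Z$ is invariant, so
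$$0=\int_Z\bar\xi(\sigma_t\,\omega_t^{d-1})=\int_Z\bar\xi\xi\omega_t\cdot\omega_t^{d-1}+(d-1)\int_Z\sigma_t\bar\sigma_t\,\omega_t^{d-2}.$$
Adding the conjugate equation gives
$$\frac d{dt}\int_Z\omega_t^d=2d(d-1)\int_Z\sigma_t\bar\sigma_t\,\omega_t^{d-2}.$$
This is non-negative as long as $\omega_t$ is Kähler. Suppose there were a first time at which $\omega_t$ is not Kähler. At that time $\omega_t$ would be nef with positive volume on all subvarieties, contradicting (0.1.a). ∎

We call $T$ *bounded* if $t\mapsto T\cdot e^{tA}x$ is bounded on $t\geq0$, for all admissible $A$ and all $x\in H^{1,1}$. Direct images of bounded currents are clearly bounded.

**2.3 Corollary** *(a) If $\gamma\in\overline{NA}(X)$ is rational and $\gamma-[T]\in\overline{NA}(X)$, then $T$ is bounded.*

*(b) If $g:V\to X$ is projective, not necessarily surjective, and $g_*T$ is bounded, then $T$ is bounded.*

**Proof.** It suffices to test Kähler classes $x$. In (a), $\gamma$ is a Hodge class, so
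$$0\leq T\cdot e^{tA}x\leq\gamma\cdot e^{tA}x=\gamma\cdot x.$$
In (b), choose a Kähler class $\omega$ on $X$ and a line bundle class $\ell$ on $V$ such that $g^*\omega+\ell-x$ is Kähler. Then $0\leq T\cdot e^{tA}x\leq g_*T\cdot e^{tA}\omega+T\cdot\ell$. ∎

**2.4 Lemma** *Let $M\subset H^2(X,\mathbf Q)$ be a polarizable Hodge substructure such that $M_{\mathbf R}$ contains a Kähler class. Then $X$ is projective.*

**Proof.** A polarization $\Psi$ is positive definite on $M^{1,1}_{\mathbf R}$, and $\Psi(\sigma,\bar\sigma)<0$ for $0\neq\sigma\in M^{2,0}$. The nef classes in $M^{1,1}_{\mathbf R}$ of volume at least 1 form a closed convex set. By (2.2), this set is stable under all $e^{tA}$ with $t\geq0$.

Let $x$ be its unique point of least norm. It is annihilated by $\mathfrak g^{0,0}$, whose real part acts by isometries. For $\xi\in\mathfrak g^{1,-1}$, minimality gives $0\leq\Psi(Ax,x)=2\Psi(\xi x,\overline{\xi x})$, so $\xi x=0$. The pieces $\mathfrak g^{p,-p}$ with $|p|\geq2$ annihilate $x$ for reasons of type. Thus $x$ is a big class in $NS(X)_{\mathbf R}$. Hence $X$ is Moishezon, and therefore projective. ∎

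## 3. Torsion loci and a Morse inequality

We begin with a statement of Ax–Schanuel type. Its proof adapts the argument of Blázquez-Sanz, Casale, Freitag and Nagloo [BCFN21] to currents on manifolds which need not be algebraic.

**3.1 Lemma** *Let $Z^\circ$ be Zariski open in a compact Kähler manifold $Z$. Let $W=W_0\oplus W_1$ be a complex local system on $Z^\circ$ with $W_0$ constant and $\mathfrak mW_1=W_1$, where $\mathfrak m$ is the Lie algebra of the algebraic monodromy group. Fix an extension of $W_1\otimes\mathcal O$ to $Z$ for which the connection is meromorphic. Let $\sigma$ be a closed holomorphic $W$-valued 1-form on $Z^\circ$ which is meromorphic on $Z$. Assume:*

*(a) the Zariski closure of the affine monodromy of a primitive of $\sigma$ contains all translations;*

*(b) $\sigma\wedge T=0$ on $Z^\circ$ for a generic current $T$.*

*Then $\sigma:T_Z\to W\otimes\mathcal O$ is surjective at a general point.*

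**Proof.** Shrink $Z^\circ$ so that $\sigma$ has constant rank. By (b), a meromorphic function which is constant along $\ker\sigma$ is constant.

Let $P\to Z^\circ$ be the frame bundle of $W_1\otimes\mathcal O$. In a flat trivialization write $\sigma=dy$. To a frame $p$, extended by the identity on $W_0$, associate the affine map $w\mapsto y+pw$. This defines a multivalued map $\Psi:P\to GL(W_1)\ltimes W$. The form $\Omega=\Psi^{-1}d\Psi$ is single-valued and equivariant, and it is meromorphic on the projective completion of $P$. Its kernel $\mathcal K$ is the horizontal lift of $\ker\sigma$.

Consider meromorphic reductions $P'\subset P$ to algebraic subgroups $G'$, defined over Zariski open sets and tangent to $\mathcal K$. Choose one with $G'$ minimal. The map $\kappa(p)=\Omega(T_pP')$, with values in a Grassmannian, is meromorphic and $G'$-equivariant. It is constant along $\mathcal K$, because $\Psi|P'$ factors locally through the leaf space of $\mathcal K$.

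Invariant rational functions on the closure of the image of $\kappa$ therefore give meromorphic functions on $Z$ which are constant along $\ker\sigma$. So they are constant, and by Rosenlicht's theorem there is a dense orbit $G'\cdot\mathfrak h$. Then $\kappa^{-1}(\mathfrak h)$ is again a reduction tangent to $\mathcal K$. By minimality, $\kappa$ is constant with value $\mathfrak h$.

By the Maurer–Cartan equation, $\mathfrak h$ is a Lie algebra. A subgroup of finite index of the affine monodromy is conjugate into the connected Lie group defined by $\mathfrak h$. So the algebraic hull $\bar{\mathfrak h}$ contains $W$ and a conjugate of $\mathfrak m$. Chevalley's theorem gives $W_1\subset[\bar{\mathfrak h},\bar{\mathfrak h}]\subset\mathfrak h$. Moreover $\mathfrak h$ and $\bar{\mathfrak h}$ have the same image in the vector group $W_0$. Hence $\mathfrak h$ projects onto $W$, which is the claim. ∎

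If $W$ is semisimple, then (a) holds as soon as $[\sigma]$ does not come from a proper local subsystem. Indeed, the translations in the closure form a subsystem $W'$. The quotient group is reductive, so it fixes a point of $W/W'$.

**(3.2)** Let $(\Lambda,Q)$ be a polarized variation of weight one on a compact Kähler manifold $V$. Then $H^1(V,\Lambda)$ is a Hodge structure of weight two [Zu79, §2]. The harmonic forms of types $(2,0)$, $(1,1)$ and $(0,2)$ lie respectively in
$$\mathcal A^{1,0}(\Lambda^{1,0}),\qquad\mathcal A^{1,0}(\Lambda^{0,1})\oplus\mathcal A^{0,1}(\Lambda^{1,0}),\qquad\mathcal A^{0,1}(\Lambda^{0,1}).$$
For a harmonic form $h$ of pure type, $Q(h,\bar h)$ is therefore a closed semidefinite $(1,1)$-form. Its sign in the middle type is opposite to its sign in the other two.

We call a Hodge substructure $H\subset H^1(V,\Lambda)$ *null along $T$* if $T\cdot Q(h,\bar h)=0$ for all $h\in H_{\mathbf C}$ of pure type. Equivalently, $h\wedge T=0$ for all harmonic forms with class in $H_{\mathbf C}$. It suffices to check this on generators of pure type.

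**3.3 Theorem** *Let $T$ be extremal with carrier $V$, and let $H\subset H^1(V,\Lambda)$ be null along $T$. Assume that there is a proper analytic set $A\subset V$ such that every subvariety $Z\not\subset A$ with $H|_Z=0$ is Moishezon. Then there is a constant $c>0$ with the following property.*

*Let $a,b$ be closed semipositive $(1,1)$-forms, with $a$ positive on a dense open set. If the class $a-b$ is nef on every Moishezon subvariety, then*
$$a\cdot T\geq c\,b\cdot T.$$

**Proof.** If $H=0$, then $V$ is Moishezon and we take $c=1$. So let $H\neq0$. After a finite étale cover, the algebraic monodromy group of $\Lambda$ is connected.

(1) *A section of a family of tori.* The inclusion of $H$ is a Hodge class $\tau\in H^1(V,\Lambda\otimes H^*)$. Let $W$ be the common kernel of the flat endomorphisms of $\Lambda\otimes H^*$ which annihilate $\tau$. These endomorphisms form a Hodge substructure. So $W$ is a subvariation of weight $-1$, and it has a real polarization. By semisimplicity, $\tau\in H^1(V,W)$, and $\tau$ comes from no smaller subsystem, even over $\mathbf C$.

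Multiply $\tau$ by an integer to make it integral, and identify it with its harmonic form. Then
$$\tau\in\mathcal A^{1,0}(W^{-1,0})\oplus\mathcal A^{0,1}(W^{0,-1}),\qquad\tau\wedge T=0.$$
On the universal covering choose a real primitive $u$ of $\tau$ which is equivariant up to translations in $W_{\mathbf Z}$. Since $\bar\partial u$ has values in $F^0$, the map $u$ defines a holomorphic section $\nu$ of
$$J=W_{\mathbf C}/(F^0+W_{\mathbf Z})\simeq W_{\mathbf R}/W_{\mathbf Z}.$$
Thus $u$ is the Betti map of $\nu$.

(2) *The map $u$ is a submersion $T$-almost everywhere.* For abelian schemes, statements of this kind are due to Gao [Ga20].

Regard $u$ as a smooth section of a flat complex affine bundle with fibre $W_{\mathbf C}$. Then $\Phi=u+F^0$ is a holomorphic affine subbundle. Since $\tau\wedge T=0$, the current $u_*T$ on the projective completion of $\Phi$ is closed and positive of bidimension $(1,1)$. It is extremal, because a closed current of order zero supported on the submanifold $u(V)$ is determined by its projection to $V$.

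Let $Z$ be a resolution of its carrier, and lift $u_*T$ to $Z$. The covariant derivative $\sigma$ of the tautological section over $\Phi$ satisfies $u^*\sigma=\tau$. So it annihilates the lifted current. Since $Z\to V$ is surjective, the monodromy over $Z$ has finite index in the monodromy over $V$. Hence (3.1) applies.

It follows that $\sigma:T_{u(x)}\Phi\to W_{\mathbf C}$ is onto for $T$-almost all $x$. Its image is $\tau(T_xV)+F^0$, where $T_xV$ is the real tangent space. As $W_{\mathbf C}=W_{\mathbf R}\oplus F^0$, we obtain $\tau(T_xV)=W_{\mathbf R}$.

In particular $W$ has only the types $(-1,0)$ and $(0,-1)$. The real polarization therefore defines a closed semipositive $(1,1)$-form $\beta_J$ on $J$, positive on the fibres, with $[m]^*\beta_J=m^2\beta_J$. Put
$$\beta=\nu^*\beta_J,\qquad 2r={\rm rank}\,W,\qquad d=\dim V,\qquad k=d-r.$$
Then $\beta\wedge T=0$ and $\beta^{r+1}=0$. We have $k\geq1$, since $\tau$ annihilates the directions of $T$. The form $\beta^r$ is the pull-back under $u$ of a constant volume form. It is non-zero exactly on the non-empty open set $U$ where $u$ is a submersion.

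(3) *The torsion loci.* Let $Z_m$ be the sum of those components of $\{m\nu=0\}$ which meet $U\setminus A$. They have dimension $k$, and the zero scheme is generically reduced along them. The map $u$ is locally constant on them. So $H$ vanishes on them and they are Moishezon. Hence
$$a^{k-1}b\cdot Z_m\leq a^k\cdot Z_m.\tag{i}$$
On $U\setminus A$, the cycle $Z_m$ consists of the fibres of $u$ over $\frac1mW_{\mathbf Z}$. Riemann sums give
$$\liminf_{m\to\infty}\,m^{-2r}a^{k-1}b\cdot Z_m\geq c_1\,a^{k-1}b\,\beta^r,\tag{ii}$$
with $c_1>0$ independent of $a$ and $b$.

Fix a Kähler form $\omega$ on $V$. On the blow-up of the zero section of $J$, the class $C(\beta_J+\omega)$ minus the exceptional divisor is Kähler for some constant $C$. Put $L=C(m^2\beta+\omega)$. Take a log resolution of the ideal of $\{m\nu=0\}$, and let $E$ be the resulting effective divisor. Then $N=L-E$ is nef. Expanding $L^r-N^r$ gives
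$$a^kL^r\geq a^k\cdot E\cdot N^{r-1}\geq a^k\cdot Z_m.\tag{iii}$$
For the last inequality, note that over each component of $Z_m$ there is a component of $E$ on whose general fibre $N$ has degree one.

Combining (i), (ii) and (iii), we obtain $a^k\beta^r\geq c_2\,a^{k-1}b\,\beta^r$ with $c_2=c_1/C^r$.

(4) *Conclusion.* Put $c=c_2/2k$. As $t\to\infty$,
$$(a+t\beta)^d-dc\,(a+t\beta)^{d-1}b=\binom dr\,t^r\,(a^k\beta^r-kc\,a^{k-1}b\,\beta^r)+O(t^{r-1}).$$
The last bracket is at least $\frac12a^k\beta^r>0$. By (0.1.b), the class $a+t\beta-cb$ is big for large $t$. Now apply (1.2) and use $\beta\cdot T=0$. ∎

## 4. Fibrations over projective manifolds

**(4.1)** Let $T$ be extremal with carrier $V$, and let $g:V\to Y$ be holomorphic. We call $g$ *controlled* if the following holds after replacing $V$ by a cover and $T$ by an extremal lift. There are a variation $\Lambda$ as in (3.2), a substructure $H\subset H^1(V,\Lambda)$ null along $T$, and a proper analytic set $A$, such that $g(Z)$ is Moishezon whenever $Z\not\subset A$ and $H|_Z=0$.

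Pull-back on $H^1$ under a surjective map is injective. So such data persist on further covers.

We call $g$ *dominated* if there is a Hodge class $\gamma\in H_2(Y,\mathbf Q)$ with $g^*x\cdot T\leq x\cdot\gamma$ for all nef classes $x$ on $Y$.

We consider two types of compact Kähler manifolds $Y$ with a fibration $f:Y\to B$ onto a projective manifold.

**(A)** There is a class $\lambda\in H^2(Y,\mathbf Q)$ such that $\lambda^{1,1}$ is Kähler and $\lambda^{2,0}$ vanishes on every subvariety contained in a fibre.

**(B)** Some smooth fibre is a torus, and $\mathcal R$ extends to $B$.

In type (A) all fibres are Moishezon. The type is preserved by projective morphisms $Y'\to Y$ which map fibres into fibres: add to the pull-back of $\lambda$ a small relatively ample class.

Suppose that all holomorphic 2-forms on $Y$ vanish on the general fibre of $f$. Then a modification of $Y$ has type (A). Indeed, after flattening, the fibres form a family of homologous cycles of some dimension $l$. If $l\geq2$, the form $\sigma\bar\sigma\omega^{l-2}$ has integral zero on all of them, for every 2-form $\sigma$ and Kähler form $\omega$. So we can start from any rational class near $\omega$.

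**4.2 Proposition** *If $Y$ has type (A) and $T$ is bounded, then $g$ is controlled.*

**Proof.** Replace $Y$ by a resolution of $g(V)$ and $B$ by a resolution of the Stein factorization, and then pass to covers. We may thus assume that $g$ is surjective and that (0.5.1) holds. Boundedness is preserved by (2.3.b). We may also assume that $\dim B$ and the relative dimension $l$ are positive, since otherwise $Y$ is projective.

The current $T_Y=g_*T$ is bounded, and $T_B=f_*T_Y$ is generic. Put $\omega=\lambda^{1,1}$ and $v=\omega^l\cdot F$. Polarize $\mathcal R$ by $Q(x,y)=\int_Fxy\lambda^{l-1}$.

(1) *Definition of $H$.* The Hodge structures $H^2(Y)/L^1$, $L^1/L^2$ and $L^2$ are polarizable. Hence
$$\mathfrak uH^2(Y)\subset L^1,\qquad\mathfrak uL^1\subset L^2,\qquad\mathfrak uL^2=0.$$
Put $H=e(\mathfrak u\lambda)\subset H^1(B^\circ,\mathcal R)$. Since $\lambda-\omega\in L^1_{\mathbf R}$, this is a Hodge structure. It is spanned over $\mathbf C$ by the pure classes $e(\xi\omega)$ and their conjugates, where $\xi\in\mathfrak u^{1,-1}$ or $\xi\in\mathfrak u^{0,0}$ is real.

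For such $\xi$ put $\eta=(\xi\bar\xi+\bar\xi\xi)\omega\in L^2_{\mathbf R}$. In the two cases, $e^{tA}\omega$ equals $\omega-t\eta$ and $\omega+t\xi\omega+t^2\eta/4$ respectively. Boundedness gives
$$T_Y\cdot\eta=0.\tag{4.2.1}$$

(2) *We have $H^{2,0}\subset H^1(B^\circ,\Lambda_{\mathbf C})$.* Let $\xi\in\mathfrak u^{1,-1}$ and $\sigma=\xi\omega$. Write $\eta=f^*\alpha+[D]$ with $D$ a vertical real divisor.

The class $\eta$ vanishes on every subvariety of a fibre, because $\mathfrak u$ annihilates the cohomology of projective manifolds. By the negativity lemma for vertical divisors (see [HL26, Lemma 2.2]), $D$ is a pull-back. So we may assume $\eta=f^*\alpha$.

Since $\bar\xi$ annihilates $f_*(\sigma\omega^l)\in H^2(B)$, we obtain
$$v\alpha=f_*(\eta\,\omega^l)=-2l\,\{\Theta\},\qquad\Theta=f_*(\sigma\wedge\bar\sigma\wedge\omega^{l-1})\geq0.$$
By (4.2.1) and (1.2), $\Theta\wedge T_B=0$ on $B^\circ$.

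The form $\sigma$ vanishes on the fibres. Contracting it with lifts of tangent vectors of $B^\circ$ defines a closed holomorphic 1-form $\sigma_1$ with values in $\mathcal R^{1,0}$, which represents $\pm e(\sigma)$. Up to a constant, $\Theta(w,\bar w)$ is the square of the Hodge norm of $\sigma_1(w)$. Hence $\sigma_1\wedge T_B=0$. Moreover $\sigma_1$ is square integrable, and therefore meromorphic for Deligne's extension.

Let $W$ be one of the irreducible subvariations in a decomposition of $\mathcal R'_{\mathbf C}$. It is not unitary, so $W^{1,0}\neq W$ and $\mathfrak mW=W$. The component of $\sigma_1$ in $W$ has values in $W^{1,0}$, so it is nowhere surjective. By (3.1) and the remark following it, its class is zero. This proves the claim.

(3) *We have $H\subset H^1(B,\Lambda)$.* Identify $L^1/L^2$ with its image under $e$, and put $M=(\mathbf Q\lambda+L^1)/L^2$. Then $\mathfrak uM=H$, so $M/H$ is semisimple. Hence there is $\lambda'\in\lambda+L^1$ such that $\mathbf Q\lambda'+H$ is a Hodge substructure of $M$.

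Divide this substructure by the kernel of the projection $H\to H^1(B^\circ,\mathcal R')$. By (2) the quotient has type $(1,1)$, so $G$ acts trivially on it. Since $\mathfrak u\lambda'=H$, the projection is zero. Now apply (0.5.c).

(4) *$H$ is null along $T$.* By (0.5.c) there is a class $\theta\in H^1(Y,f^*\Lambda)$ whose restriction to the fibres is the element of $\Lambda\otimes\Lambda\subset\mathcal R\otimes\Lambda$ dual to $Q$. Let $h=e(\xi\omega)$ be one of the generators in (1). The Leray spectral sequence is multiplicative, so
$$\xi\omega\equiv\pm Q(f^*h,\theta)\pmod{L^2_{\mathbf C}}.$$
The outer terms in (0.5.c) are polarizable. Hence $\bar\xi h=0$ and $\bar\xi\theta=f^*h'$ for some $h'\in H^1(B,\Lambda_{\mathbf C})$. Moreover
$$0=\bar\xi f_*(\theta\,\omega^l)=vh'+l\,f_*(\theta\cdot\bar\xi\omega\cdot\omega^{l-1})=vh'\pm l\bar h.$$
The last equality is checked over $B^\circ$, again by multiplicativity. It follows that
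$$\bar\xi\xi\omega=\pm\frac lv\,f^*Q(h,\bar h).$$
This class is real, so it equals $\eta/2$. By (4.2.1), $T_Y\cdot f^*Q(h,\bar h)=0$.

(5) *Algebraicity.* Let $Z\subset V$ meet the preimage of $B^\circ$, and assume $H|_Z=0$. Let $B'$ be a resolution of $f(g(Z))$. Then $H|_{B'}=0$. Let $Y'\to B'$ be a resolution of the main component of $Y\times_BB'$, unchanged over $B^\circ$.

By (3) we have $e(\lambda'^{\,2,0})\in H_{\mathbf C}$. So on $Y'$ the class $\lambda'^{\,2,0}$ lies in $L^2_{\mathbf C}$, and it comes from $B'$. By (0.6), $Y'$ carries a line bundle which is ample on the general fibre. Since $B'$ is projective, $Y'$ is Moishezon, and so is $g(Z)$. ∎

**4.3 Proposition** *If $Y$ has type (B) and $g$ is dominated, then $g$ is controlled.*

**Proof.** Let $\Lambda$ be the extension of $\mathcal R$ to $B$. A Kähler class gives a real polarization $Q_\omega$. We first change the Hodge filtration to make $\Lambda$ polarizable over $\mathbf Q$, cf. [CHL19]. A flat rational alternating form $Q$ near $Q_\omega$ can be written as $Q_\omega(s\,\cdot,s\,\cdot)$, where $s$ is a flat self-adjoint real automorphism near the identity. Transporting the Hodge filtration by $s^{-1}$ gives a variation polarized by $Q$. We use this structure on $E=H^1(Y,f^*\Lambda)$.

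Choose $\theta\in E$ as in step (4) above. Every invariant class in $H^2(F)=\bigwedge^2H^1(F)$ is the restriction of $Q(s'\theta,\theta)$ for a flat endomorphism $s'$. Further, $e(L^1)\subset H^1(B,\Lambda)$ and $e(Q(f^*h,\theta))=\pm h$. Therefore
$$H^2(Y,\mathbf Q)=L^2+Q(E\otimes E).\tag{4.3.1}$$

Let $H\subset E$ be the radical of the rational form $\gamma\cdot Q(\cdot,\cdot)$. The class $\gamma$ is non-negative on nef classes. So by (3.2), this form polarizes $E/H$ up to sign. Since $g$ is dominated, $g^*H$ is null along $T$.

Suppose that $H$ vanishes on a subvariety $Z\subset Y$. By (4.3.1), the image of $H^2(Y,\mathbf Q)$ in $H^2(\tilde Z,\mathbf Q)$ is polarizable. Its sum with $NS(\tilde Z)_{\mathbf Q}$ is polarizable too, and its real span contains a Kähler class. By (2.4), $Z$ is Moishezon. ∎

## 5. Symplectic varieties

In this section $S$ is a non-projective primitive symplectic variety of dimension $2n$, with a Kähler class $\omega$. By (0.4.c), $q$ is negative semidefinite on $NS(S)$. The form $q$ identifies the Hodge classes in $H_2(S,\mathbf Q)$ with $NS(S)_{\mathbf Q}$. We say that $S$ has type **(C)** if $NS(S)$ is negative definite.

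**5.1 Lemma** *Let $x$ be a real $(1,1)$-class orthogonal to $NS(S)$, with $q(x)\geq0$ and $q(x,\omega)>0$. Then $x$ is nef.*

**Proof.** Otherwise $x+s\omega$ is nef but not Kähler for some $s>0$. It is big, because $q(x+s\omega)>0$. By (0.2.b) it vanishes on a curve $C$. But $x\cdot C=0$ and $\omega\cdot C>0$. ∎

**5.2 Proposition** *If $S$ has type (C) and $g:V\to S$ is dominated, then $g(V)$ is Moishezon. In particular $g$ is controlled.*

**Proof.** Let $x$ be the orthogonal projection of $\omega$ to $NS(S)^\perp$. Then $q(x)=q(x,\omega)>0$, so $x$ is nef and big. Since $x\cdot\gamma=0$, we have $g^*x\cdot T=0$. By (1.4), $g(V)$ lies in one fibre of the fibration given by (0.2.b). ∎

For smooth $S$, the next statement is part of the SYZ conjecture, proved in [OAI26d]; see also [EM26]. We reduce the singular case to (0.3.b) by deformation. We follow Matsushita [Mt16] in deforming the fibration, and we use Markman's twists [Ma14].

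**5.3 Proposition** *If $S$ does not have type (C), then it has a fibration onto a projective variety with Lagrangian general fibre.*

**Proof.** There is a line bundle $L$ with $q(L)=0$ and $q(L,\omega)>0$. It is orthogonal to $NS(S)$, hence nef by (5.1).

By the relation $x^{2n}=c\,q(x)^n$, a non-zero semiample isotropic class defines a fibration with $n$-dimensional base, on whose general fibre $\sigma$ vanishes. So it suffices to find an effective divisor $D\in|mL|$ and to apply (0.3.a) to $(S,\varepsilon D)$.

Let $(S_t,L_t)_{t\in\mathcal D}$ be the locally trivial deformation over a small connected piece $\mathcal D$ of the smooth hypersurface $L^\perp$. The sets
$$\Sigma_m=\{t\in\mathcal D\mid h^0(S_t,mL_t)>0\},\qquad m\geq1,$$
are analytic. We show that one of them equals $\mathcal D$.

(1) For a rational plane $P\ni L$ with $q(L,P)\neq0$, put $\mathcal D_P=\mathcal D\cap P^\perp$. This is a smooth hypersurface of $\mathcal D$ if it is non-empty. It is non-empty when $P$ is near the plane spanned by $L$ and $\omega$. Its very general member is projective, with $NS_{\mathbf Q}=P$.

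The members outside all $\mathcal D_P$ are non-projective, so $L_t$ is nef on them by (5.1). Taking limits of currents on the simultaneous resolution, we see that $L_t$ is pseudoeffective for all $t$.

(2) We claim that $P$ can be chosen such that $L_t$ is nef for very general $t\in\mathcal D_P$.

Suppose that $L_t$ is negative on an extremal ray of $\overline{NE}(S_t)$. Take an effective $\mathbf Q$-divisor $D\equiv L_t+\varepsilon M$, with $M$ ample. Choose $\varepsilon$ so small that $D\leq L_t/2$ on the ray and that the class of $D$ lies in a fixed bounded set. On the simultaneous resolution, the pull-back of $D$ has bounded degree, hence bounded multiplicities. So $(S_t,cD)$ is klt for a constant $c>0$ independent of $t$ and $P$.

By the bound on the length of extremal rays, the ray contains a curve $C$ with
$$0<-L_t\cdot C\leq8n/c.$$
Thus $P$ is spanned by $L$ and a vector of the dual lattice of $H^2(S,\mathbf Z)$ whose product with $L$ is a bounded non-zero integer. Such planes form a discrete subset of the affine space $\{x\in H^2(S,\mathbf R)/\mathbf RL\mid q(L,x)=1\}$. The rational planes are dense in that space. This proves the claim.

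(3) For such $P$ and $t$, the bundle $L_t$ is semiample, by (0.3.b) and $H^1(\mathcal O_{S_t})=0$. Write $mL_t=\phi^*N$, where $\phi$ is the Lagrangian fibration and $N$ is very ample.

Let $g_{ij}$ be transition functions of $N$. The vector fields $v_{ij}$ dual to $\phi^*d\log g_{ij}$ under the symplectic form extend over the singular locus, by normality. They are vertical, they commute, and they form a cocycle. Regluing by $\exp(zv_{ij})$ gives a locally trivial deformation of $S_t$ on which $\phi$ persists. This defines a curve in $\Sigma_m$ through $t$.

The derivative of the period along this curve is a non-zero multiple of $L$. Since $q(L,P)\neq0$, the curve is transversal to $\mathcal D_P$.

So a very general point of $\mathcal D_P$ lies on a component of some $\Sigma_m$ which is not contained in $\mathcal D_P$. By Baire's theorem, one such component contains an open subset of the hypersurface $\mathcal D_P$. It must be all of $\mathcal D$. ∎

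## 6. A structure theorem

The following is a form of the decomposition theorem (0.4) in families. For smooth symplectic factors, the isotriviality in step (4) goes back to Campana [Ca06].

**6.1 Theorem** *Every compact Kähler manifold $X$ has a cover which admits a projective morphism to a finite product of spaces of types (A), (B) and (C).*

**Proof.** (1) After blowing up, the MRC fibration is a morphism $X\to Z$ onto a non-uniruled Kähler manifold. All holomorphic 2-forms on $X$ come from $Z$. Applying (0.6) to a rational class near a Kähler class shows that $X\to Z$ is projective. So it suffices to treat $Z$.

For this it is enough to find a meromorphic map from a cover of $Z$ to a product of the required kind which is generically finite onto its image. Thus we may pass freely to modifications and covers.

By (0.3.a) we may assume that $Z$ is a klt Kähler space with a fibration onto a projective variety $B$, whose general fibre $F$ is klt with $K_F\equiv0$. We fix a very general point $b\in B$. Only countably many coverings and components of cycle spaces can occur below, and $b$ is chosen general for all of them.

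(2) *We may assume that $F_b$ is a product as in (0.4).* Shrink $B$ to an Artin neighbourhood $B^\circ$ over which $Z_{\rm reg}$ is a topological fibre bundle. Then $B^\circ$ is aspherical, and $\pi_1(B^\circ)$ is an iterated extension of finitely generated free groups. So this group is good in the sense of Serre [Se94, I.2.6].

Consequently every subgroup of finite index in $\pi_1(F_{\rm reg})$ is cut out by a subgroup of finite index in the fundamental group of the total space. By Grauert–Remmert, the corresponding covering extends to a normal finite covering of $Z$. Apply this to the subgroup given by (0.4), and take the Stein factorization.

(3) *Projections extend.* Let $p:F_b\to Y_b$ be the projection to a factor, or the quotient of a torus by a subtorus. The fibres of $p$ form an irreducible component of the cycle space of $F_b$. Let $Y$ be the normalization of a component of the relative cycle space which contains them. It is compact and Kähler [Fu78, Va89].

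By the choice of $b$, the space $Y$ dominates $B$, and $Y_b$ is a fibre of the Stein factorization $Y\to B'$. The universal cycle maps bimeromorphically to the main component of $Z\times_BB'$, since it does so over this fibre. Thus, after base change, $p$ is induced by a meromorphic map to $Y$.

The product of the maps attached to all factors is generically finite onto its image. It remains to treat each family $Y\to B'$.

(4) *Factors other than the torus.* If all 2-forms on a resolution of $Y$ vanish on the general fibre, then a modification of $Y$ has type (A), by (4.1).

Otherwise $S=Y_b$ is primitive symplectic, and a 2-form $\sigma$ on $Y$ restricts to its symplectic form. Near $S$, and outside a set of codimension two, vector fields on $B'$ have unique lifts which are $\sigma$-orthogonal to the fibres. These lifts extend by normality, and their flows trivialize the family near $S$.

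The graphs of the resulting isomorphisms between $S$ and the nearby fibres lie in a component of the relative cycle space of $S\times Y\to B'$. This component is generically finite over $B'$, because $H^0(T_S)=0$. So after a base change $Y$ is bimeromorphic to $S\times B'$.

Projective manifolds have type (A) over a point. If $S$ is not projective, then either it has type (C), or a modification of it has type (A), by (5.3) and (4.1).

(5) *The torus factor.* Resolve $Y$ without changing the smooth fibres, and arrange (0.5.1). The torus $Y_b$ is isogenous to the product of two quotient tori, with first cohomology $\Lambda_b$ and $\mathcal R'_b$. Extend both quotient maps by (3).

The first family has type (B). On the second, a holomorphic 2-form induces a flat map $\mathcal R'^*_{\mathbf C}\to\mathcal R'_{\mathbf C}$ whose image has type $(1,0)$. This image is unitary, hence zero. So all 2-forms vanish on the general fibre, and a modification has type (A). ∎

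## 7. Proof of the Main Theorem

**7.1 Theorem** *Let $X$ be a compact Kähler manifold. Every rational class $\gamma\in\overline{NA}(X)$ lies in $\overline{NE}(X)$.*

**Proof.** (1) *Passing to a cover.* Let $\pi:X'\to X$ be a cover as in (6.1). Taking an equivariant resolution of the Galois closure, we may assume that $\pi$ is generically Galois, with group $\Gamma$ acting on $X'$. By (1.1) and (1.3), $\gamma=\pi_*\gamma'$ with $\gamma'\in\overline{NA}(X')$. After averaging, $\gamma'$ is $\Gamma$-invariant.

An invariant class $w\in H^2(X',\mathbf R)$ agrees with $\pi^*\pi_*w/|\Gamma|$ over the étale locus. So $w$ is the sum of a pull-back and the class of an invariant divisor, which we may take to be exceptional. If $w$ vanishes on all contracted curves, this divisor is zero by the negativity lemma.

Dually, the invariant class $\gamma'-\pi^*\gamma/|\Gamma|\in\ker\pi_*$ is a real combination of contracted curves. Adding non-negative multiples of these curves, we make $\gamma'$ rational without changing $\pi_*\gamma'$. So we may assume that $X$ itself has a projective morphism to a product $\prod Y_i$ as in (6.1).

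(2) *Reduction to projective subvarieties.* Let $\mathcal C\subset\overline{NA}(X)$ be the closed cone generated by the images of $\overline{NA}(Z)$, for all holomorphic maps $Z\to X$ from projective manifolds.

Choose an effective 1-cycle $\gamma_1$ such that the smallest face $\mathcal F$ of $\overline{NA}(X)$ containing $\gamma_0=\gamma+\gamma_1$ has maximal dimension. The face $\mathcal F$ consists of the classes dominated by a multiple of $\gamma_0$. It contains $\gamma$ and all curves. On a projective manifold every class in $\overline{NA}$ is dominated by a complete intersection curve, so $\mathcal C\subset\mathcal F$. We claim that
$$\mathcal C=\mathcal F.$$

Otherwise there is a $(1,1)$-class $\alpha$ which is non-negative on $\mathcal C$ and negative somewhere on $\mathcal F$. Fix a Kähler form $\omega$, and let $\delta>0$ be minimal such that $\alpha+\delta\omega\geq0$ on $\mathcal F$. There is an extremal current $T$ with $[T]\in\mathcal F$ and $(\alpha+\delta\omega)\cdot T=0$.

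For $\varepsilon>0$, the class $\alpha+(\delta+\varepsilon)\omega$ is positive on $\mathcal F\setminus\{0\}$. Since $\mathcal F=\overline{NA}(X)\cap{\rm span}\,\mathcal F$, Hahn–Banach gives a Kähler form $a_\varepsilon$ whose class agrees with it on $\mathcal F$. Then
$$a_\varepsilon\cdot T=\varepsilon\,\omega\cdot T,\qquad a_\varepsilon-\delta\omega\geq0\ \text{ on }\mathcal C.$$

Lift $T$ to a resolution $V$ of its carrier. The lift is bounded by (2.3). Each map $V\to Y_i$ is dominated, by a multiple of the image of $\gamma_0$. Both properties persist on covers of $V$. Apply (4.2), (4.3) and (5.2) to the factors in succession, and take the direct sums of the resulting variations $\Lambda$ and substructures $H$.

Let $Z\subset V$ be a subvariety with $H|_Z=0$, not contained in a certain proper analytic set. Its images in all $Y_i$ are Moishezon. Since $V\to\prod Y_i$ is projective, $Z$ is Moishezon. So (3.3) applies to the pull-backs of $a=a_\varepsilon$ and $b=\delta\omega$. It gives
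$$\varepsilon\,\omega\cdot T\geq c\,\delta\,\omega\cdot T,$$
with $c>0$ independent of $\varepsilon$. This is absurd for small $\varepsilon$. Hence $\gamma\in\mathcal C$.

(3) *From $\mathcal C$ to curves.* The images of the groups $H_2(Z,\mathbf Q)$, for $Z$ projective, span a polarizable Hodge substructure of $H_2(X,\mathbf Q)$. On polarizable Hodge structures there is a functorial projection $p$ onto the Hodge classes.

For projective $Z$, the projection $p$ does not change degrees on divisors. So it maps $\overline{NA}(Z)$ into $\overline{NE}(Z)$, by Kleiman's criterion. Therefore $p(\mathcal C)\subset\overline{NE}(X)$, and $\gamma=p(\gamma)\in\overline{NE}(X)$. ∎

**(7.2) Proof of the Main Theorem.** (1) Let $X$ be smooth. The cone $\overline{NA}(X)\cap N_1(X)$ has non-empty interior in the rational subspace $N_1(X)$. So its rational points are dense, and (7.1) gives the claim.

In general, let $\mu:\tilde X\to X$ be a resolution. By (0.1), a class in $\overline{NA}(X)\cap N_1(X)$ lifts to $\overline{NA}(\tilde X)$. The lift lies in $N_1(\tilde X)$, because $\mu_*N_1(\tilde X)=N_1(X)$ and $\ker\mu_*$ is spanned by curves. Now apply the smooth case.

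(2) By (0.2.a), a negative face of $\overline{NA}(X)$ is spanned by curves. So it is a face of $\overline{NE}(X)$.

Conversely, let $\mathcal F$ be a negative face of $\overline{NE}(X)$, and suppose $\gamma_1+\gamma_2\in\mathcal F$ with $\gamma_j\in\overline{NA}(X)$. Write $\gamma_j=\delta_j+C_j$ as in (0.2.a), with $(K_X+\Delta)\cdot\delta_j\geq0$ and $C_j$ an effective real 1-cycle. Then $\delta_1+\delta_2$ lies in $N_1(X)$, hence in $\overline{NE}(X)$ by (1), hence in $\mathcal F$. Since $\mathcal F$ is negative, $\delta_1=\delta_2=0$. Thus $\gamma_j\in\overline{NE}(X)$, and so $\gamma_j\in\mathcal F$.

Therefore $\mathcal F$ is a face of $\overline{NA}(X)$. The remaining assertions follow from (0.2.a).

(3) Suppose that $R$ is extremal. Then $\varphi$ and the contraction from (2) have connected projective fibres and contract the same curves. So they coincide, and $Y$ is Kähler.

Conversely, let $\omega_Y$ be a Kähler class on $Y$. Then $m\varphi^*\omega_Y-(K_X+\Delta)$ is Kähler for large $m$. So $\varphi^*\omega_Y$ cuts out a negative face of $\overline{NA}(X)$. This face is spanned by curves contracted by $\varphi$, so it equals $R$. ∎

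By Hahn–Banach, part (1) of the Main Theorem has the following dual form.

**7.3 Corollary** *Let $X$ be as in the Main Theorem, and let $\alpha$ be a real $(1,1)$-class. Then $\alpha$ is positive on $\overline{NE}(X)\setminus\{0\}$ if and only if there is a Kähler class $\omega$ with $\omega\cdot C=\alpha\cdot C$ for all curves $C\subset X$.*
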